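\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage{enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}_2}
\newcommand{\Id}{{\rm Id}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\brak}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\begin{flushleft}\textbf{\underline{#1}}\end{flushleft}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Optimal data for strong solutions of the Landau-Coulomb equation]{Strong solutions of the homogeneous Landau-Coulomb equation: the optimal class of initial data and the sharp smoothing rate}
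\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the finite-energy initial measures for which the homogeneous Landau-Coulomb equation has a solution in $L^1(0,T;L^\infty)$. The criterion is the integrability in time of an explicit maximal function $N(t)$ of the datum, taken over ellipsoids that the datum itself determines. We show that $\norm{f(t)}_{L^\infty}$ is comparable to $N(t)$, with absolute constants. For data in $L^p\cap L^1_m$, this gives the exact range of validity of a theorem of Golding and Loher, namely $p>\frac32$ and $m>\frac32\frac{p-1}{p-3/2}$, and the exact exponent in their smoothing estimate. Existence, uniqueness and the two-sided bound persist whenever $tN(t)$ is small, a condition that allows some singularities stronger than $|v|^{-2}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

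The homogeneous Landau-Coulomb equation describes how the velocity distribution $f(t,v)\ge0$, $v\in\R^3$, of a plasma relaxes under collisions. It reads
\begin{equation}\label{eq:landau}
\partial_t f=\nabla\cdot\big(A[f]\nabla f-f\nabla a[f]\big)=A[f]:\nabla^2f+f^2,
\end{equation}
where
\[
A[f]=\frac{|v|^2\Id-v\otimes v}{8\pi|v|^3}\ast f=\nabla^2\Big(\frac{|v|}{8\pi}\ast f\Big),\qquad a[f]=\operatorname{tr}A[f]=\frac1{4\pi|v|}\ast f .
\]
We are interested in the solutions for which $\norm{f(t)}_{L^\infty}$ is integrable at $t=0$. This is the class in which Fournier \cite{Fournier} proved uniqueness. We ask exactly which initial data produce such solutions, and how large the solutions are.

Arsen'ev and Peskov \cite{AP} treated bounded data. Golding and Loher \cite{GL} reached data in $L^p\cap L^1_m$ with
\begin{equation}\label{eq:GL}
p>\frac32,\qquad m>\frac92\,\frac{p-1}{p-3/2},
\end{equation}
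by proving $\norm{f(t)}_{L^\infty}\le C(1+t^{-\beta^*})$ for an explicit $\beta^*(p,m)\in(\frac3{2p},1)$. Golding, Gualdani and Loher \cite{GGL} then obtained the rate $t^{-3/(2p)}$ when $p\ge3/2$ and $\int f_{in}^p\brak v^{9/2}<\infty$. At the endpoint $p=3/2$, where Fournier's theorem no longer applies, uniqueness was proved by Gualdani and Sun \cite{GuSun} for $\brak v^5f_{in}\in L^{3/2}$. He, Ji and Luo \cite{HJL} proved it in a weighted logarithmic refinement of $H^{-1/2}$.

For rougher data, the starting point is the theorem of Guillen and Silvestre \cite{GS} that the Fisher information decreases. Desvillettes, Golding, Gualdani and Loher \cite{DGGL} and Ji \cite{Ji} used it to construct global smooth solutions from data with finite entropy and enough moments. Recently, Xu \cite{Xu} bounded $\norm{f(t)}_{L^\infty}$ at positive times in terms of the mass, energy and entropy alone.

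The results above give sufficient conditions and upper bounds. Those of \cite{GL,GGL} rest on the ellipticity estimate $A[f]\ge c\brak v^{-3}\Id$, which ignores both the anisotropy of $A[f]$ and the diffusion that a concentrated piece of the solution generates for itself. Here we determine the whole matrix $A[f(t)](v)$ from the initial datum, up to absolute constants. This leads to a condition that is necessary as well as sufficient.

\subsection{Main Results}
We write $\brak z_r=(r^2+|z|^2)^{1/2}$, $\brak z=\brak z_1$ and $\norm f_{L^1_m}=\int|f|\brak v^m$. Let $\cM$ be the set of non-zero, non-negative measures on $\R^3$ with finite mass and second moment. A \emph{strong solution} on $[0,T]$ with datum $\mu\in\cM$ is a non-negative $f\in L^\infty(0,T;L^1_2)\cap L^1(0,T;L^\infty)$ such that, for all $\varphi\in C^2_b$ and $t\le T$,
\begin{equation}\label{eq:weak}
\int f(t)\varphi=\int\varphi\dd\mu+\int_0^t\!\!\int f\,\cL\varphi,\qquad \cL\varphi:=A[f]:\nabla^2\varphi+2\nabla a[f]\cdot\nabla\varphi .
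\end{equation}
A \emph{smooth solution} on $(0,T]$ with datum $\mu$ is a non-negative $C^\infty$ solution of \eqref{eq:landau} that lies in $L^\infty(0,T;L^1_2)$, is bounded on $[s,T]\times\R^3$ for every $s>0$, and converges weakly to $\mu$ as $t\to0$. Weak convergence is always tested against bounded continuous functions.

Our first result is the optimal form of \cite[Theorem 1.1]{GL}.

\begin{theorem}\label{thm:Lp}
Let $1\le p<\infty$ and $m\ge2$. For $p>\frac32$, set
\[
m_*=\frac32\,\frac{p-1}{p-3/2},\qquad \vartheta=\frac{p-1}{m(p-3/2)},\qquad
\frac1\beta=1+\Big(p-\frac32\Big)\max\Big\{\frac{2-5\vartheta}3,\ \frac{2-3\vartheta}5\Big\}.
\]
\begin{enumerate}[(i)]
\item Suppose $p>\frac32$ and $m>m_*$, so that $\frac3{2p}<\beta<1$. Let $f_{in}\ge0$ satisfy
\begin{equation}\label{eq:class}
\norm{f_{in}}_{L^1}\ge1,\qquad \norm{f_{in}}_{L^p}+\norm{f_{in}}_{L^1_m}\le B .
\end{equation}
There are $T,C>0$, depending only on $p,m,B$, and a unique strong solution on $[0,T]$ with datum $f_{in}$. It is smooth for $t>0$, converges to $f_{in}$ in $L^p$ as $t\to0$, and satisfies $\norm{f(t)}_{L^\infty}\le Ct^{-\beta}$.
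\item The exponent in (i) is optimal. There are $B,c>0$, depending only on $p,m$, such that for every small $t$ some datum obeying \eqref{eq:class} has $\norm{f(t)}_{L^\infty}\ge ct^{-\beta}$. Moreover, there is a single such datum for which $\limsup_{t\to0}t^{\beta'}\norm{f(t)}_{L^\infty}=\infty$ for all $\beta'<\beta$.
\item The range in (i) is optimal. If $p\le\frac32$, or if $p>\frac32$ and $m\le m_*$, some non-negative $f_{in}\in L^p\cap L^1_m$ admits no strong solution on any time interval.
\end{enumerate}
\end{theorem}

The threshold $m_*$ is one third of the one in \eqref{eq:GL}, and for $p>3$ finite energy is enough. The exponent of \cite{GL} simplifies to $1/\beta^*=1+(p-\frac32)\frac{2-9\vartheta}3$, so $\beta<\beta^*$ throughout the range \eqref{eq:GL}.

Theorem \ref{thm:Lp} follows from a statement about arbitrary data. Given $\mu\in\cM$, define the regularized potential and the length $\ell_t(v)>0$ by
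\begin{equation}\label{eq:ell}
U_r(v)=\int\frac{\mu(\mathrm{d}w)}{\brak{v-w}_r},\qquad \ell_t(v)^2=t\,U_{\ell_t(v)}(v).
\end{equation}
The second equation has a unique positive root, because $U_r$ decreases in $r$. Next, set
\begin{equation}\label{eq:Sigma}
\Sigma_t(v)=t\int\frac{\brak{v-w}^2_{\ell_t(w)}\Id-(v-w)\otimes(v-w)}{\brak{v-w}^3_{\ell_t(w)}}\,\mu(\mathrm{d}w),
\end{equation}
\begin{equation}\label{eq:N}
E_t(v)=\big\{w:|\Sigma_t(v)^{-1/2}(w-v)|<1\big\},\qquad N(t)=\sup_{v\in\R^3}\frac{\mu(E_t(v))}{|E_t(v)|}.
\end{equation}
One should think of $E_t(v)$ as the region explored up to time $t$ by a particle that starts at $v$.

\begin{theorem}\label{thm:main}
A measure $\mu\in\cM$ is the datum of a strong solution on some time interval if and only if
\begin{equation}\label{eq:criterion}
\int_0^1N(t)\dd t<\infty .
\end{equation}
In that case the strong solution is unique, it is smooth for $t>0$, and for all sufficiently small $t$,
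\begin{equation}\label{eq:twosided}
C^{-1}N(t)\le\norm{f(t)}_{L^\infty}\le CN(t),
\end{equation}
where $C$ is an absolute constant.
\end{theorem}

\begin{corollary}\label{cor:compact}
A compactly supported $\mu\in\cM$ is the datum of a strong solution if and only if
\begin{equation}\label{eq:besov}
\int_0^1\sup_v\mu(B_r(v))\,\frac{\dd r}{r^2}<\infty .
\end{equation}
\end{corollary}

The estimate \eqref{eq:twosided} does not stop at Fournier's class. Our last result is invariant under both scalings of \eqref{eq:landau}, and its constants involve neither mass, nor energy, nor entropy.

\begin{theorem}\label{thm:small}
There are absolute constants $\eps_0,\eps_1,C>0$ such that the following holds for all $\mu\in\cM$ and $T>0$.
\begin{enumerate}[(i)]
\item If $tN(t)\le\eps_1$ on $(0,T]$, there is a smooth solution with datum $\mu$ such that
\begin{equation}\label{eq:small}
t\norm{f(t)}_{L^\infty}\le\eps_0\qquad\text{for }0<t\le T.
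\end{equation}
\item Any smooth solution obeying \eqref{eq:small} satisfies \eqref{eq:twosided} and $C^{-1}\Sigma_t(v)\le tA[f(t)](v)\le C\Sigma_t(v)$ for all $0<t\le T$ and $v\in\R^3$.
\item At most one smooth solution with datum $\mu$ obeys \eqref{eq:small}.
\end{enumerate}
\end{theorem}

The hypothesis of (i) holds, for small $T$, whenever $\brak vf_{in}\in L^{3/2}$, which includes the endpoint $m=m_*$. It also holds for arc length on a smooth closed curve, and for singularities $|v|^{-2-\alpha}$ with $\alpha>0$ small, which do not belong to $L^{3/2}$; see Remark \ref{rem:examples}. Our uniqueness class differs from that of \cite{GuSun}. For short times it contains the $L^{3/2}$ solutions of \cite{GGL}, which satisfy $t\norm{f(t)}_{L^\infty}\to0$.

One always has $tN(t)\le C$. When $tN(t)$ is not small, we determine neither the size of the solution nor whether it is unique. In particular, we do not settle uniqueness for general data in $L^p$ with $p<3/2$. Our statements are local in time. The solutions can be continued globally by applying \cite[Theorem 1.1]{Xu} to Schwartz approximations of $f(T)$, but we will not use this.

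Several ingredients have precedents. The strength of the self-generated diffusion was studied by Cabrera, Gualdani and Guillen \cite{CGG}. Xu \cite{Xu} combines it with the fast tangential diffusion at large velocities, and the same mechanism produces the second branch of $\beta$. Changes of variables adapted to the anisotropy of $A[f]$ appear in \cite{CSS}. The length $\ell_t$ is analogous to the critical radius in the theory of Schr\"odinger operators \cite{Shen}, and Lemma \ref{lem:geometry}(d) is modeled on H\"ormander's slowly varying and temperate metrics \cite{Hormander}. The use of negative Sobolev norms for uniqueness comes from \cite{AGS,GuSun,HJL}.

\subsection{Outline of the Paper}
Section \ref{sec:prelim} collects known facts. Section \ref{sec:geometry} studies $\ell_t$, $\Sigma_t$ and $N$, without using the equation. Section \ref{sec:smoothing} contains the main a priori estimate, which is Theorem \ref{thm:small}(ii). In Section \ref{sec:existence} we construct solutions and prove Theorems \ref{thm:Lp} and \ref{thm:main} and Corollary \ref{cor:compact}. Section \ref{sec:uniqueness} proves Theorem \ref{thm:small}(iii).

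\section{Preliminaries}\label{sec:prelim}

Unless stated otherwise, the constants $c$, $C$ and those implicit in $\lesssim$ and $\asymp$ are absolute. We abbreviate $M(t)=\norm{f(t)}_{L^\infty}$, $A=A[f]$ and $a=a[f]$. Recall that $\nabla\cdot A=\nabla a$ and $-\Delta a=f$.

If $0\le g\le M$, splitting the integral at $|z|=r$ and optimizing in $r$ gives
\begin{equation}\label{eq:split}
\int\frac{g(z)}{|z|^2}\dd z\lesssim\Big(M\int\frac{g(z)}{|z|}\dd z\Big)^{1/2}.
\end{equation}
This, a similar splitting for $a$, and the form of the kernel of $A$ yield
\begin{equation}\label{eq:coeff}
0\le A\le\frac a2\,\Id,\qquad |\nabla a|^2\lesssim Ma,\qquad a\lesssim\norm f_{L^1}^{2/3}M^{1/3}.
\end{equation}
The first inequality implies that $A$ has two eigenvalues comparable to $a$.

By a cutoff argument, a smooth solution satisfies $\frac{\rm d}{{\rm d}t}\int f\varphi=\int f\cL\varphi$ whenever $\varphi$ and its first two derivatives grow at most linearly. It conserves mass and energy. Symmetrizing the drift term gives $|\int f\cL\varphi|\lesssim\norm{\nabla^2\varphi}_{L^\infty}\int fa$. Hence, if $tM(t)\le K$, then
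\begin{equation}\label{eq:trace}
\Big|\int f(t)\varphi-\int\varphi\dd\mu\Big|\lesssim K^{1/3}\mu(\R^3)^{5/3}\,t^{2/3}\norm{\nabla^2\varphi}_{L^\infty},\qquad\varphi\in C^2_b .
\end{equation}

\begin{proposition}\label{prop:known}\leavevmode
\begin{enumerate}[(i)]
\item {\rm\cite[Theorem 2]{Fournier}} A datum $\mu\in\cM$ has at most one strong solution.
\item {\rm(\cite{HST}, as stated in \cite[Theorem 2.1]{GL})} A non-negative Schwartz datum generates a Schwartz solution, which exists as long as it remains bounded.
\item Let $f_j$ be smooth solutions on $(0,T]$ whose data converge weakly to $\mu\in\cM$. Suppose that the energies of $f_j$ and the quantities $t\norm{f_j(t)}_{L^\infty}$ are uniformly bounded. Then a subsequence converges locally uniformly to a smooth solution with datum $\mu$.
\item If $\mu\in\cM$ has a density bounded by $K$, there is a smooth solution with datum $\mu$ on $(0,T]$ for every $T<1/K$, and $M(t)\le K/(1-Kt)$.
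\end{enumerate}
\end{proposition}

\begin{proof}
Parts (iii) and (iv) are standard. On $[s,T]$ the $f_j$ are uniformly bounded, with controlled mass and energy. So their coefficients are bounded and locally uniformly elliptic. The De Giorgi-Nash-Moser and Schauder estimates then bound all derivatives locally, as in \cite[Lemmas 5.1 and 5.2]{GL}. Tightness gives convergence in $L^1$ at each time, hence convergence of the coefficients, and \eqref{eq:trace} identifies the datum of the limit. This proves (iii). For Schwartz data, (iv) follows from (ii) and the maximum principle for the non-divergence form of \eqref{eq:landau}. The general case follows by approximation and (iii).
\end{proof}

We also use the local maximum principle and the H\"older estimate of Krylov and Safonov.

\begin{lemma}[{\cite{KS}, \cite[Chapter VII]{Lieberman}}]\label{lem:KS}
Let $u\ge0$ be a smooth solution of $\partial_\tau u=\tilde A:\nabla^2u+\tilde cu$ in $Q=(\frac12,1]\times B_1$, where $\Lambda^{-1}\Id\le\tilde A\le\Lambda\,\Id$ and $|\tilde c|\le2$. There are $C,\gamma>0$, depending only on $\Lambda$, such that
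\[
u(1,0)\le C\int_Qu,\qquad |u(1,y)-u(1,0)|\le C|y|^\gamma\sup_Qu\quad\text{for }|y|<1 .
\]
\end{lemma}

\section{Geometry of the Initial Datum}\label{sec:geometry}

Fix $\mu\in\cM$. Let $\delta_t(v)^2$ be the smallest eigenvalue of $\Sigma_t(v)$, and put
\[
J_t(v)=\int\brak{v-w}_{\ell_t(v)}^{-3}\,\mu(\mathrm{d}w).
\]
We omit the arguments $t$ and $v$ when they are clear. Note that \eqref{eq:ell} gives $\ell^3\le t\mu(\R^3)$ and $tJ\le1$.

\begin{lemma}\label{lem:geometry}
Let $0<s\le t$ and $v,w\in\R^3$.
\begin{enumerate}[(a)]
\item The function $\ell_t$ is $\frac14$-Lipschitz, and $\frac13\le t\partial_t\ell_t/\ell_t\le\frac12$. In particular,
\[
(s/t)^{1/2}\le\frac{\ell_s}{\ell_t}\le(s/t)^{1/3},\qquad \frac34\le\frac{\brak{v-w}_{\ell_t(w)}}{\brak{v-w}_{\ell_t(v)}}\le\frac54 .
\]
\item We have $\Sigma\le\frac43\ell^2\Id$, $E\subset B_{2\ell}(v)$, $|E|\asymp\ell^2\delta$ and $\delta^2\gtrsim t\ell^2J$.
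\item We have $(s/t)^2\,\Sigma_t\le\Sigma_s\le(s/t)^{1/2}\,\Sigma_t$.
\item If $|w-v|\le2\ell_t(v)$, then $\Sigma_t(w)\asymp\Sigma_t(v)$. In general,
\[
\Sigma_t(w)\lesssim\big(1+|\Sigma_t(v)^{-1/2}(w-v)|^2\big)\Sigma_t(v).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Differentiating \eqref{eq:ell} gives
\[
\ell(2+tJ)\,\partial_t\ell=\frac{\ell^2}t,\qquad \ell(2+tJ)\,\nabla\ell=-t\int\frac{v-w}{\brak{v-w}_\ell^3}\,\mu(\mathrm{d}w).
\]
Since $|z|\le\brak z_\ell^2/(2\ell)$, the last expression has norm at most $\ell/2$. The claims follow.

(b) The integrand in \eqref{eq:Sigma} has the double eigenvalue $\brak{v-w}_{\ell_t(w)}^{-1}$, and its third eigenvalue is smaller. Thus, with $I=t\int\brak{v-w}^{-1}_{\ell_t(w)}\dd\mu\in[\frac45\ell^2,\frac43\ell^2]$, we have $\Sigma\le I\,\Id$ and $\operatorname{tr}\Sigma\ge2I$. So the two largest eigenvalues of $\Sigma$ are comparable to $\ell^2$, and the first three claims follow.

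For the last one, let $d(w)=\brak{v-w}_{\ell_t(v)}$. By (a), $\brak{w-w'}_{\ell_t(w)}\lesssim d(w)+d(w')$. We use \eqref{eq:ell} at the point $w$, symmetrize, and apply the inequality $\frac{x^{-3}+y^{-3}}{x+y}\ge\frac1{2x^3y}$:
\[
\int\frac{\ell_t(w)^2}{d(w)^3}\,\mu(\mathrm{d}w)\gtrsim t\iint\frac{\mu(\mathrm{d}w)\mu(\mathrm{d}w')}{d(w)^3(d(w)+d(w'))}\gtrsim t\iint\frac{\mu(\mathrm{d}w)\mu(\mathrm{d}w')}{d(w)^3d(w')}=\ell^2J .
\]
This gives $\delta^2\gtrsim t\ell^2J$. It also shows that, for unit vectors $\xi$,
\begin{equation}\label{eq:form}
\Sigma_t(v)\xi\cdot\xi\asymp t\int\frac{|(v-y)\times\xi|^2+\ell_t(y)^2+\ell_t(v)^2}{\brak{v-y}^3_{\ell_t(v)}}\,\mu(\mathrm{d}y).
\end{equation}

(c) With $z=v-w$ and $r=\ell_t(w)$, the quadratic form of the integrand in \eqref{eq:Sigma} is
\[
\frac1{\brak z_r}\cdot\frac{|z\times\xi|^2+r^2}{|z|^2+r^2}.
\]
If $r$ is replaced by $\theta r$ with $\theta\le1$, the first factor is multiplied by a number in $[1,\theta^{-1}]$ and the second by a number in $[\theta^2,1]$. By (a), we may take $\theta\ge(s/t)^{1/2}$.

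(d) Let $\ell=\ell_t(v)$ and $\rho=|w-v|$. If $\rho\le2\ell$, then $\ell_t(w)\asymp\ell$, and the integrands in \eqref{eq:form} at $v$ and at $w$ are comparable. Suppose now that $\rho>2\ell$. Then $\ell_t(w)\le\rho$, and $Y:=|\Sigma_t(v)^{-1/2}(w-v)|^2\gtrsim\rho^2/\ell^2$. Fix a unit vector $\xi$.

If $|\xi\cdot(w-v)|\ge\rho/2$, then (b) and the Cauchy-Schwarz inequality give $\Sigma_t(w)\xi\cdot\xi\lesssim\rho^2\lesssim Y\,\Sigma_t(v)\xi\cdot\xi$.

Otherwise $|(w-v)\times\xi|\ge\frac{\sqrt3}2\rho$. We claim that the integrand of \eqref{eq:form} at $w$ is at most $C\rho^2/\ell^2$ times the integrand at $v$. For $|y-w|\ge\rho/4$, the denominator at $w$ is at least a constant times that at $v$, and the numerator is larger by a factor at most $C\rho^2/\ell^2$. For $|y-w|<\rho/4$, the integrand at $v$ is $\gtrsim1/\rho$ and the integrand at $w$ is $\lesssim1/\ell_t(w)$. So it suffices to show $\ell_t(w)\gtrsim\ell^2/\rho$. Since $\brak{w-y}_{\ell_t(w)}\lesssim(\rho/\ell)\brak{v-y}_\ell$ for all $y$, equation \eqref{eq:ell} gives $\ell_t(w)^2\gtrsim\ell^3/\rho\ge\ell^4/\rho^2$.
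\end{proof}

We introduce a smoothed average of $\mu$ over $E_t(v)$, and an isotropic companion of $N$:
\[
\phi_{t,v}(w)=\big(1+|\Sigma_t(v)^{-1/2}(w-v)|^2\big)^{-2},\qquad P_t(v)=\frac1{|E_t(v)|}\int\phi_{t,v}\dd\mu,\qquad
\eta(t)=\sup_v\frac{t\,\mu(B_{2\ell_t(v)}(v))}{\ell_t(v)^3}.
\]
For fixed $v$, the quantities $\ell_t(v)$, $\Sigma_t(v)$ and $P_t(v)$ are continuous in $(t,\mu)$ for weak convergence. Indeed, the $\ell_t$ are uniformly Lipschitz, so they converge locally uniformly, and the integrand in \eqref{eq:Sigma} is $O(1/\ell_t(v))$. In particular, $N$ is lower semicontinuous.

\begin{lemma}\label{lem:N}\leavevmode
\begin{enumerate}[(a)]
\item We have $\sup_vP_t(v)\asymp N(t)$, and $N(s)\lesssim N(t)$ for $t/2\le s\le t$.
\item For $r\ge\ell_t(v)$ we have $\mu(B_r(v))\lesssim N(t)r^3$. Moreover,
\begin{equation}\label{eq:self}
\Big(\frac{\mu(E)}{|E|}\Big)^2\lesssim\frac{\mu(E)}{t\ell^3},\qquad \eta(t)\lesssim tN(t)\lesssim\eta(t)^{1/2}\lesssim1 .
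\end{equation}
\item Suppose $tN(t)\le\eps$ on $(0,T]$. Then the function $\tilde N$ associated with any mollification of $\mu$ satisfies $t\tilde N(t)\lesssim\sqrt\eps$ on $(0,T]$.
\item If \eqref{eq:criterion} holds, then the potential $U_0$ is bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:geometry}(d), there is $c\in(0,1)$ such that $|\Sigma_t(y)^{-1/2}(w-y)|<c$ implies $y\in E_t(w)$ and $|E_t(w)|\asymp|E_t(y)|$. Hence, for $\varphi\ge0$,
\[
\inf_{E_t(y)}\varphi\lesssim\int\varphi(w)\frac{\mathbf 1_{E_t(w)}(y)}{|E_t(w)|}\dd w .
\]
Integrating in $y$, we obtain
\begin{equation}\label{eq:cover}
\int\inf_{E_t(y)}\varphi\ \mu(\mathrm{d}y)\lesssim N(t)\int\varphi\dd w .
\end{equation}

(a) If $w\in E_t(y)$, Lemma \ref{lem:geometry}(d) gives $|\Sigma_t(v)^{-1/2}(w-y)|\lesssim\brak{\Sigma_t(v)^{-1/2}(y-v)}$. So $\phi_{t,v}(w)\gtrsim\phi_{t,v}(y)$. Since $\int\phi_{t,v}\asymp|E_t(v)|$, \eqref{eq:cover} yields $P_t\lesssim N(t)$. The reverse bound holds because $\phi_{t,v}\ge\frac14$ on $E_t(v)$. The second claim follows from Lemma \ref{lem:geometry}(c), which gives $E_s\subset E_t$ and $|E_s|\asymp|E_t|$.

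(b) For $y\in B_r(v)$ we have $E_t(y)\subset B_{4r}(v)$, so we apply \eqref{eq:cover} to the indicator of $B_{4r}(v)$. This also gives $\eta\lesssim tN$. Next, $\delta^2\gtrsim t\ell^2J\gtrsim t\mu(E)/\ell$ and $|E|\asymp\ell^2\delta$ give the first inequality in \eqref{eq:self}, and therefore $tN\lesssim\eta^{1/2}$. Finally, $\mu(B_{2\ell}(v))\lesssim\ell U_\ell(v)=\ell^3/t$.

(c) We claim that
\begin{equation}\label{eq:linear}
\mu(B_{2r}(v))\lesssim\eps\big(rU_r(v)+r^3/T\big)\qquad\text{for all }r>0,\ v\in\R^3 .
\end{equation}
If $r\le\ell_T(v)$, then $r=\ell_t(v)$ for some $t\le T$, and the claim is $\eta(t)\lesssim\eps$. Otherwise it follows from (b) at time $T$. Now \eqref{eq:linear} is linear in $\mu$ and translation invariant, so it passes to mollifications. Evaluating it at the length \eqref{eq:ell} of the mollified measure gives $\tilde\eta(t)\lesssim\eps$ for $t\le T$. We conclude by \eqref{eq:self}.

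(d) Let $W(r)=\int_r^\infty\mu(B_\rho(v))\rho^{-2}\dd\rho$. Then $W(r)\asymp U_r(v)$ and $W(0)=U_0(v)$. By (b), $\mu(B_\ell(v))\lesssim tN(t)\,\ell\,W(\ell)$. So, by Lemma \ref{lem:geometry}(a),
\[
-\frac{\rm d}{{\rm d}t}\log W(\ell_t(v))=\frac{\mu(B_\ell(v))}{\ell\,W(\ell)}\,\frac{\partial_t\ell}\ell\lesssim N(t).
\]
Since $W(\ell_1(v))\lesssim\ell_1(v)^2\le\mu(\R^3)^{2/3}$, integration over $(0,1)$ finishes the proof.
\end{proof}

\begin{remark}\label{rem:examples}
By \eqref{eq:self}, $tN(t)$ is small as soon as $\mu(B_{2r}(v))/(rU_r(v))$ is small for all $v$ and all small $r$. Here are three examples.

If $\brak vf_{in}\in L^{3/2}$, H\"older's inequality gives $\mu(B_{2r}(v))=o(r)\brak v^{-1}$ uniformly in $v$, while $U_r(v)\ge c_\mu\brak v^{-1}$. By H\"older's inequality again, this covers $L^p\cap L^1_{m_*}\cap L^1_2$.

For arc length on a smooth closed curve, the ratio is $O(1/|\log r|)$.

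Finally, let $f_{in}=\theta(v)|v|^{-2-\alpha}\mathbf 1_{B_1}$, with $\theta$ measurable, $1\le\theta\le2$ and $0<\alpha\le\frac12$. Put $\rho=r+|v|$. For small $r$ we have $\mu(B_{2r}(v))\lesssim r^3\rho^{-2-\alpha}$. If $\rho\le r^{1/2}$, then $U_r(v)\gtrsim\rho^{-\alpha}/\alpha$. Otherwise we use that $U_r(v)\gtrsim1$ near the support. The ratio is therefore $\lesssim\alpha+r^{3/4}$, and Theorem \ref{thm:small}(i) applies when $\alpha$ is below an absolute constant.
\end{remark}

\section{Two-Sided Short Time Smoothing}\label{sec:smoothing}

This section proves the following estimate. Together with Lemma \ref{lem:N}(a), it gives Theorem \ref{thm:small}(ii).

\begin{proposition}\label{prop:main}
There is an absolute constant $\eps_0\in(0,\frac12)$ with the following property. Let $f$ be a smooth solution on $(0,T]$ with datum $\mu$, and suppose $tM(t)\le\eps\le\eps_0$ on $(0,T]$. Then, for all $0<t\le T$ and $v\in\R^3$,
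\begin{gather}
tA(t,v)\asymp\Sigma_t(v),\label{eq:A}\\
f(t,v)\lesssim P_t(v)\lesssim M(t),\label{eq:f}\\
t|\nabla^2A(t,v)|\lesssim\eps|\log\eps| .\label{eq:D2A}
\end{gather}
\end{proposition}

It suffices to treat solutions that are bounded on $(0,T]\times\R^3$. For the general case, apply the result to $f(s+\cdot)$ at time $t-s$ and let $s\to0$, using the continuity of $\Sigma$ and $P$ in $(t,\mu)$.

In each step we fix $(t,v)$, write $\ell=\ell_t(v)$, $\delta=\delta_t(v)$ and $J=J_t(v)$, and use $w$ as the variable of integration, with $z=w-v$. Balls are centered at $v$. The conclusion of each step holds at every $(t,v)$, and later steps use it at other points.

\step{Step 1: Upper bound on the potential}

Let $\lambda(s,w)=\sqrt{s\,a(s,w)}$. By \eqref{eq:coeff},
\begin{equation}\label{eq:lambda}
|\nabla\lambda|\lesssim\sqrt\eps,\qquad |\nabla a|\lesssim\sqrt\eps\,\lambda/s .
\end{equation}
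Define $\Lambda=\max\{1,\sup_{s,w}\lambda(s,w)/\ell_s(w)\}$. This number is finite. Indeed, $f$ is bounded and has finite energy, so $a(s,w)\le C_f\brak w^{-1}$, while $\ell_s(w)^2/s\ge c_f\brak w^{-1}$ by \eqref{eq:ell}. We show that $\Lambda\lesssim1$.

Take $r=\Lambda\ell$ and $\varphi=\brak z_r^{-1}$. For $s\le t$, set $y=\lambda(s,w)/\brak z_r$ and $\sigma=(s/t)^{1/3}$. Then
\[
|\cL\varphi|\lesssim s^{-1}\big(y^2+\sqrt\eps\,y\big)\varphi .
\]
Lemma \ref{lem:geometry}(a) and \eqref{eq:lambda} give two bounds on $y$. From $\lambda(s,w)\le\Lambda\sigma\ell+C\sqrt\eps|z|$ we get $y\le\sigma+C\sqrt\eps$. From $\lambda(s,w)\le\Lambda\sigma\ell_t(w)$ we get $y\le\frac54\Lambda\sigma$. Using the first bound for $\sigma>1/\Lambda$ and the second for $\sigma\le1/\Lambda$,
\[
\int_0^t\sup_w\big(y^2+\sqrt\eps\,y\big)\frac{\dd s}s\lesssim1+\eps\log\Lambda .
\]
Gr\"onwall's lemma now gives $\int f(t)\varphi\lesssim\Lambda^{C\eps}U_r(v)\le\Lambda^{C\eps}\ell^2/t$. Therefore
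\[
t\,a(t,v)\lesssim tM(t)r^2+t\int f(t)\varphi\lesssim\big(\eps\Lambda^2+\Lambda^{C\eps}\big)\ell^2 .
\]
Taking the supremum over $(t,v)$, we find $\Lambda^2\le1+C\eps\Lambda^2+C\Lambda^{C\eps}$. For small $\eps_0$, this forces $\Lambda\lesssim1$.

\step{Step 2: Transport of slowly varying weights}

Let $\varphi>0$ be bounded and continuous, and suppose that $\varphi(w')\asymp\varphi(w)$ whenever $|w'-w|\le\ell_t(w)$. We claim that
\begin{equation}\label{eq:transport}
\int f(s)\varphi\asymp\int\varphi\dd\mu\qquad\text{for }0<s\le t.
\end{equation}
Fix a non-negative $\chi\in C_c^\infty(B_1(0))$ with $\chi\ge1$ on $B_{1/2}(0)$, and set
\[
\tilde\varphi(w)=\int\varphi(y)\,\chi\Big(\frac{w-y}{\ell_t(y)}\Big)\frac{\dd y}{\ell_t(y)^3}.
\]
Since $\ell_t$ is $\frac14$-Lipschitz, we have $\tilde\varphi\asymp\varphi$ and $|\nabla^k\tilde\varphi|\lesssim\ell_t^{-k}\tilde\varphi$ for $k=1,2$. In particular, these derivatives grow at most linearly. By Step 1 and \eqref{eq:lambda}, $a\lesssim\ell_s^2/s$ and $|\nabla a|\lesssim\ell_s/s$. Hence $|\cL\tilde\varphi|\lesssim s^{-1}(s/t)^{1/3}\tilde\varphi$, and Gr\"onwall's lemma gives \eqref{eq:transport}.

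The functions $|z|+\ell_t(w)\asymp\brak z_\ell$ and $|z\times\xi|+\ell_t(w)$ vary slowly in the above sense. So \eqref{eq:transport} applies to
\[
\brak z_\ell^{-1},\qquad\brak z_\ell^{-3},\qquad\psi:=\frac{|z\times\xi|^2+\ell_t(w)^2}{\brak z_\ell^3}\quad(|\xi|=1).
\]
The first weight gives $a(t,v)\gtrsim\ell^2/t$. With Step 1, the definition of $J$ and \eqref{eq:Sigma}, we obtain, for $s\le t$,
\begin{equation}\label{eq:three}
t\,a(t,v)\asymp\ell^2,\qquad \int f(s)\brak z_\ell^{-3}\asymp J\lesssim\frac{\delta^2}{t\ell^2},\qquad t\int f(s)\psi\asymp\Sigma_t(v)\xi\cdot\xi .
\end{equation}

\step{Step 3: The near field}

We next show that
\begin{equation}\label{eq:morrey}
\int_{B_\rho}f(t)\lesssim\Big(\frac\rho\ell\Big)^{3/2}\frac{\ell\delta^2}t\qquad\text{for }0<\rho\le\ell .
\end{equation}
No lower bound on the smallest eigenvalue of $A$ is available yet. The argument uses only the two large eigenvalues.

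Let $s\in[t/2,t]$ and $a_0(s)=a(s,v)\asymp\ell^2/t$. By \eqref{eq:lambda}, if $\eps_0$ is small, then $0.9\,a_0\le a\le1.1\,a_0$ on $B_{2\ell}$. Define
\[
\kappa(s)=\rho^2+2.3\int_s^ta_0(\tau)\dd\tau,\qquad G(s,w)=\kappa^{-3/4}e^{-|z|^2/\kappa}.
\]
Using $A\le\frac a2\Id$ and $|\nabla a|^2\lesssim a/t$, we have on $B_{2\ell}$
\begin{align*}
\partial_sG&=2.3\,a_0\Big(\frac3{4\kappa}-\frac{|z|^2}{\kappa^2}\Big)G,\\
A:\nabla^2G&\le2a\Big(\frac{|z|^2}{\kappa^2}-\frac1\kappa\Big)G\le a_0\Big(2.2\,\frac{|z|^2}{\kappa^2}-\frac{1.8}\kappa\Big)G,\\
2\nabla a\cdot\nabla G&\le\Big(0.1\,a_0\frac{|z|^2}{\kappa^2}+\frac Ct\Big)G .
\end{align*}
Since $2.3\cdot\frac34<1.8$, the sum satisfies $(\partial_s+\cL)G\le CG/t$.

Let $\zeta$ be a standard cutoff, equal to $1$ on $B_\ell$ and supported in $B_{2\ell}$. For $|z|\ge\ell$ we have $G+\ell|\nabla G|\lesssim\ell^{-3/2}$. Hence
\[
\frac{\rm d}{{\rm d}s}\int f\zeta G\lesssim\frac1t\int f\zeta G+\frac{\ell^{-3/2}}t\int_{B_{2\ell}}f .
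\]
At $s=t/2$ we have $\kappa\gtrsim\ell^2$, so $G\lesssim\ell^{-3/2}$. At $s=t$ we have $G\gtrsim\rho^{-3/2}$ on $B_\rho$. Finally, $\int_{B_{2\ell}}f(s)\lesssim\ell\delta^2/t$ by \eqref{eq:three}. Gr\"onwall's lemma on $[t/2,t]$ gives \eqref{eq:morrey}.

Summing \eqref{eq:morrey} over dyadic radii yields
\begin{equation}\label{eq:near}
\int_{B_\ell}\frac{f(t)}{|z|}\lesssim\frac{\delta^2}t .
\end{equation}
We also obtain a bound on the drift. Apply \eqref{eq:split} on $B_\ell$ and the Cauchy-Schwarz inequality outside $B_\ell$. By \eqref{eq:three} and \eqref{eq:near},
\begin{equation}\label{eq:drift}
|\nabla a(t,v)|\lesssim\Big(M(t)\frac{\delta^2}t\Big)^{1/2}+\Big(a(t,v)\int f(t)\brak z_\ell^{-3}\Big)^{1/2}\lesssim\frac\delta t .
\end{equation}

\step{Step 4: Proof of \eqref{eq:A}}

Fix a unit vector $\xi$, and recall that $8\pi A(t,v)\xi\cdot\xi=\int f(t)|z\times\xi|^2|z|^{-3}$. The integral over $B_\ell$ is controlled by \eqref{eq:near}, and the rest is $\lesssim\int f(t)\psi$. By \eqref{eq:three}, this proves the upper bound in \eqref{eq:A}.

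For the lower bound, let $q=|z\times\xi|^2$, $h=\brak z_\ell^{-3}$ and $\varphi=qh$. Then $|\nabla q|=2\sqrt q$, and $A:\nabla^2q=2(a-A\xi\cdot\xi)\ge a$ by \eqref{eq:coeff}. The product rule and Young's inequality give
\begin{align*}
\cL\varphi&\ge ah-Ch\sqrt q\Big(|\nabla a|+\frac a{\brak z_\ell}\Big)-C\varphi\Big(\frac a{\brak z_\ell^2}+\frac{|\nabla a|}{\brak z_\ell}\Big)\\
&\ge\frac12ah-C\Big(\frac{|\nabla a|^2}a+\frac a{\brak z_\ell^2}\Big)\varphi .
\end{align*}
For $s\in[t/2,t]$ we have $a(s,w)\asymp\ell_t(w)^2/t$, $\ell_t(w)\lesssim\brak z_\ell$ and $|\nabla a|^2\lesssim a/t$. Since $\psi=\varphi+\ell_t(w)^2h$, it follows that $\cL\varphi\ge(c\psi-C\varphi)/t$. Integrating over $[t/2,t]$ and using \eqref{eq:three},
\[
8\pi A(t,v)\xi\cdot\xi\ge\int f(t)\varphi\gtrsim\inf_{t/2\le s\le t}\int f(s)\psi\gtrsim\frac1t\,\Sigma_t(v)\xi\cdot\xi .
\]

\step{Step 5: Proof of \eqref{eq:f}}

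Let $\Sigma=\Sigma_t(v)$, $E=E_t(v)$, $\phi=\phi_{t,v}$ and $y=\Sigma^{-1/2}z$. By \eqref{eq:A}, \eqref{eq:drift} and Lemma \ref{lem:geometry}(c),(d), for $s\le t$,
\[
sA(s,w)+s^2\,\nabla a\otimes\nabla a(s,w)\lesssim\Sigma_s(w)\lesssim(s/t)^{1/2}\brak y^2\,\Sigma .
\]
In the variable $y$, we have $\phi=\brak y^{-4}$ and $|\nabla_y^k\phi|\lesssim\brak y^{-k}\phi$. Hence $|\cL\phi|\lesssim s^{-1}(s/t)^{1/4}\phi$, and
\begin{equation}\label{eq:thin}
\int f(s)\phi\asymp\int\phi\dd\mu=|E|\,P_t(v)\qquad\text{for }0<s\le t .
\end{equation}
Taking $s=t$ and using $\int\phi\asymp|E|$ gives $P_t(v)\lesssim M(t)$.

For the other inequality, consider $u(\tau,y)=f(t\tau,v+\Sigma^{1/2}y)$ on $Q=(\frac12,1]\times B_1(0)$. It solves $\partial_\tau u=\tilde A:\nabla^2u+\tilde cu$, where $\tilde A=t\Sigma^{-1/2}A\Sigma^{-1/2}$ and $\tilde c=tf\in[0,2\eps]$. By \eqref{eq:A} and Lemma \ref{lem:geometry}(c),(d), $\tilde A\asymp\Id$. Lemma \ref{lem:KS} and \eqref{eq:thin} give
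\[
f(t,v)\lesssim\sup_{t/2\le s\le t}\frac1{|E|}\int_Ef(s)\lesssim P_t(v).
\]
Since $|y|\le|z|/\delta$, the same lemma gives, with an absolute exponent $\gamma>0$,
\begin{equation}\label{eq:holder}
|f(t,w)-f(t,v)|\lesssim\frac\eps t\Big(\frac{|z|}\delta\Big)^\gamma\qquad\text{for }|z|<\delta .
\end{equation}

\step{Step 6: Proof of \eqref{eq:D2A}}

Each entry of $\nabla^2A$ is a multiple of $f$ plus a principal value convolution of $f$ with a kernel that is homogeneous of degree $-3$ and has mean zero on spheres. By \eqref{eq:holder}, the local term and the region $|z|<\delta/2$ contribute $O(\eps/t)$. The remaining region contributes at most a constant times $t^{-1}\sum\omega(r)$, where
\[
\omega(r)=\frac t{r^3}\int_{B_r}f(t)
\]
and the sum is over $r=2^k\delta$, $k\ge0$. We always have $\omega(r)\lesssim\eps$. For $r\le\ell$, \eqref{eq:morrey} and $\delta\lesssim\ell$ give $\omega(r)\lesssim(\delta/r)^{3/2}$. For $r>\ell$, we have $\omega(r)\lesssim t\,a(t,v)/r^2\lesssim(\ell/r)^2$. In each of these two ranges, the sum of the smaller of the two available bounds is $O(\eps|\log\eps|)$. This completes the proof of Proposition \ref{prop:main}. \qed

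\section{Short Time Existence}\label{sec:existence}

\subsection{Proof of Theorem \ref{thm:small}(i)}
Let $\mu_j$ be mollifications of $\mu$ at scale $1/j$. They have bounded densities and uniformly bounded energies. By Lemma \ref{lem:N}(c), their maximal functions satisfy $tN_j(t)\lesssim\sqrt{\eps_1}$ on $(0,T]$.

By Proposition \ref{prop:known}(iv), $\mu_j$ has a bounded smooth solution $f_j$ obeying \eqref{eq:small} on some interval $(0,\tau]$ with $\tau\le T$. On any such interval, Proposition \ref{prop:main} improves the bound to
\[
t\norm{f_j(t)}_{L^\infty}\le C\sqrt{\eps_1}\le\eps_0/2,
\]
provided $\eps_1$ is small enough. We restart at time $\tau$, using parts (i) and (iv) of Proposition \ref{prop:known}. The solution extends to $(0,3\tau/2]$, and on $[\tau,3\tau/2]$,
\[
t\norm{f_j(t)}_{L^\infty}\le\frac{3\eps_0/4}{1-\eps_0/4}\le\eps_0 .
\]
After finitely many steps, $f_j$ is defined on $(0,T]$ and obeys \eqref{eq:small} there. Proposition \ref{prop:known}(iii) provides a limit, which is the required solution. \qed

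\subsection{Proof of Theorem \ref{thm:main}}
Suppose \eqref{eq:criterion} holds. By Lemma \ref{lem:N}(a), $tN(t)\lesssim\int_t^{2t}N\to0$ as $t\to0$. Parts (i) and (ii) of Theorem \ref{thm:small} give a smooth solution on some $(0,T]$ with $M\asymp N$. Then $M$ is integrable, so this is a strong solution. It is unique by Proposition \ref{prop:known}(i).

Conversely, let $f$ be a strong solution on $[0,T]$, and let $0<t\le T$. Since $M$ is integrable, there is $s<t$ with $(t-s)M(s)<1$. For any such $s$, parts (i) and (iv) of Proposition \ref{prop:known} show that $f$ is smooth and bounded near time $t$, with
\[
M(t)\le\frac{M(s)}{1-(t-s)M(s)} .
\]
So $f$ is a smooth solution. Choose $T_0\le\min(T,1)$ with $\int_0^{T_0}M\le\eps_0/2$. For $t\le T_0$ we can pick $s\in(0,t)$ with $M(s)\le\eps_0/(2t)$, and then $tM(t)\le\eps_0$. By Theorem \ref{thm:small}(ii), $N\asymp M$ on $(0,T_0]$. Since $N(t)\lesssim1/t$ for all $t$, \eqref{eq:criterion} follows. \qed

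\subsection{Proof of Corollary \ref{cor:compact}}
Here constants may depend on $\mu$. Each of \eqref{eq:criterion} and \eqref{eq:besov} implies that $U_0$ is bounded. For the former this is Lemma \ref{lem:N}(d), and for the latter it follows from $U_0(v)=\int_0^\infty\mu(B_r(v))r^{-2}\dd r$. So we may assume that $U_0$ is bounded.

Lines have zero capacity, so $\mu$ is not supported on a line. Hence $\int|(v-w)\times\xi|^2\mu(\mathrm{d}w)\gtrsim1$ for all unit vectors $\xi$ and all $v$ within distance $1$ of the support. For these $v$ and small $t$, it follows that $\ell_t(v)^2\asymp t$ and $\Sigma_t(v)\asymp t\,\Id$. For all other $v$, the set $E_t(v)$ misses the support. Therefore $N(t)\asymp t^{-3/2}\sup_v\mu(B_{\sqrt t}(v))$ for small $t$. The substitution $t=r^2$ turns \eqref{eq:criterion} into \eqref{eq:besov}. \qed

\subsection{Proof of Theorem \ref{thm:Lp}}
For $p>3/2$ we have $1/\beta=\max(b_1,b_2)$, where
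\[
\frac32\,b_1=1+(p-1)\Big(1-\frac5{2m}\Big),\qquad \frac52\,b_2=2+(p-1)\Big(1-\frac3{2m}\Big).
\]
Note that $b_2>1$ exactly when $m>m_*$. Also, $b_1\ge b_2$ exactly when $\vartheta\le\frac14$, which forces $m>4$. Constants may now depend on $p,m,B$.

\step{Step 1: The upper bound}

We show that \eqref{eq:class} implies $N(t)\lesssim t^{-\beta}$ for $t\le1$. Fix $v$, and put
\[
R=\brak v,\qquad q=\mu(E_t(v)),\qquad n=\frac q{|E_t(v)|}.
\]
We may assume $q>0$. Since $\ell\lesssim1$, we have $\ell^2\gtrsim t/R$ by \eqref{eq:ell}, and $q\lesssim R^{-m}$ by the moment bound. H\"older's inequality gives $q\lesssim n^{1-p}$.

A fixed ball $B_{R_0}(0)$ carries mass at least $\frac12$. By the $L^p$ bound, its intersection with any tube of a fixed small radius carries mass at most $\frac14$. So \eqref{eq:Sigma} gives $\delta^2\gtrsim tR^{-3}$. From $|E|\asymp\ell^2\delta$ and from \eqref{eq:self}, we obtain the two bounds
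\begin{equation}\label{eq:tworegimes}
n\lesssim qR^{5/2}\,t^{-3/2},\qquad n^2\lesssim qR^{3/2}\,t^{-5/2}.
\end{equation}
For $k\le m$ we have $qR^k\lesssim q^{1-k/m}\lesssim n^{-(p-1)(1-k/m)}$. The second bound in \eqref{eq:tworegimes} thus gives $n^{b_2}\lesssim1/t$. If $m\ge5/2$, and in particular if $b_1\ge b_2$, the first gives $n^{b_1}\lesssim1/t$. Hence $N(t)\lesssim t^{-\beta}$.

Since $\beta<1$, we have $tN(t)\le\eps_1$ up to a time $T=T(p,m,B)$. Theorem \ref{thm:small}(i),(ii) and Proposition \ref{prop:known}(i) give all of part (i), except for the convergence in $L^p$.

For this we argue as in \cite{GL}. Take $T$ to be the time associated with $2B$. Approximate $f_{in}$ in $L^p\cap L^1_m$ by non-negative Schwartz data of mass at least $1$. By the above and Proposition \ref{prop:known}(i),(ii), their Schwartz solutions $f_j$ exist on $[0,T]$ and satisfy $\norm{f_j(t)}_{L^\infty}\lesssim t^{-\beta}$. Testing \eqref{eq:landau} with $f_j^{p-1}$ gives
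\[
\frac{\rm d}{{\rm d}t}\int f_j^p\le(p-1)\int f_j^{p+1}\lesssim t^{-\beta}\int f_j^p .
\]
By compactness and uniqueness, $f_j\to f$ along a subsequence, so $\norm{f(t)}_{L^p}\le e^{Ct^{1-\beta}}\norm{f_{in}}_{L^p}$. Since $f(t)$ converges weakly to $f_{in}$, uniform convexity gives strong convergence in $L^p$.

\step{Step 2: A thin disc at large velocity}

Let $p>3/2$ and $m\ge\max(2,m_*)$. We build a datum that saturates \eqref{eq:tworegimes}. Given $R\ge4$ and $\alpha\in(0,1]$, set
\[
q=\alpha R^{-m},\qquad n=R^{m/(p-1)},\qquad t=\min\big\{\alpha^{2/3}n^{-b_1},\ \alpha^{2/5}n^{-b_2}\big\},\qquad L=\sqrt{t/R},\qquad d=\frac q{nL^2}.
\]
Then $t\le1$. The two terms in the minimum are $(qR^{5/2}/n)^{2/3}$ and $(qR^{3/2}/n^2)^{2/5}$. So the choice of $t$ says precisely that
\begin{equation}\label{eq:disc}
d^2=t\max\big\{R^{-3},\ q/L\big\}.
\end{equation}
Also $d\le L$. This is clear when $d^2=tR^{-3}$. In the other case, $d/L=nt=\alpha^{2/5}n^{1-b_2}\le1$.

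Let $D$ be the cylinder $\{|w_1-R|<d,\ w_2^2+w_3^2<L^2\}$, and let $g_{R,\alpha}=n\mathbf 1_D$. This function has mass $2\pi q$, and
\[
\norm{g_{R,\alpha}}_{L^p}^p+\norm{g_{R,\alpha}}_{L^1_m}\lesssim\alpha .
\]
Consider the two kinds of data
\begin{equation}\label{eq:data}
f_{in}=\mathbf 1_{B_1(0)}+g_{R,1}\qquad\text{and}\qquad f_{in}=\mathbf 1_{B_1(0)}+\sum_{k\ge1}g_{2^{k+1},\,k^{-2}} .
\end{equation}
Both satisfy \eqref{eq:class} with $B=B(p,m)$. We claim that every disc in \eqref{eq:data}, with its own parameters $t$ and $n$, forces
\begin{equation}\label{eq:lower}
N(t)\gtrsim n .
\end{equation}

Take $v=Re_1$. The mass outside $D$ lies at distance $\gtrsim R$ from $v$, and within distance $1$ of the $e_1$-axis. Thus $R^{-1}\lesssim U_r(v)\lesssim R^{-1}+q/r$ for $r\lesssim1$. Since $q/L\le d^2/t\le1/R$, equation \eqref{eq:ell} gives $\ell_t(v)\asymp L$. Next, \eqref{eq:Sigma}, the bound $\ell_t\lesssim1$ and \eqref{eq:disc} give
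\[
\Sigma_t(v)e_1\cdot e_1\lesssim t\big(R^{-3}+q/L\big)\lesssim d^2 .
\]
So $E_t(v)\subset\{|w-v|\le CL,\ |w_1-R|\le Cd\}$. A fixed dilate of $E_t(v)$ about $v$ therefore lies in $D\cap E_t(v)$, which proves \eqref{eq:lower}.

\step{Step 3: Optimality}

Let $m>m_*$. For the first datum in \eqref{eq:data}, $t=n^{-1/\beta}$, and this takes every small value as $R$ varies. By \eqref{eq:lower} and Theorem \ref{thm:small}(ii), $M(t)\gtrsim t^{-\beta}$. For the second datum, the heights $n_k$ grow geometrically and $k^{-4/3}n_k^{-1/\beta}\le t_k\le n_k^{-1/\beta}$. So $t_k^{\beta'}M(t_k)\to\infty$ for every $\beta'<\beta$. This proves (ii).

Now let $p>3/2$ and $2\le m\le m_*$. Since $L^1_{m_*}\subset L^1_m$, we may assume $m=m_*$. Then $b_1<b_2=1$, so the second datum in \eqref{eq:data} has $t_k=k^{-4/5}/n_k$ for large $k$. The intervals $[t_k,2t_k]$ have bounded overlap. By Lemma \ref{lem:N}(a) and \eqref{eq:lower}, with $k_0$ large,
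\[
\int_0^1N\dd t\gtrsim\sum_{k\ge k_0}t_kN(t_k)\gtrsim\sum_{k\ge k_0}k^{-4/5}=\infty .
\]
By Theorem \ref{thm:main}, there is no strong solution.

Finally, let $p\le3/2$. The compactly supported function $f_{in}=|v|^{-2}\big|\log|v|\big|^{-1}\mathbf 1_{B_{1/2}(0)}$ belongs to $L^{3/2}$ and has $U_0(0)=\infty$. By Lemma \ref{lem:N}(d) and Theorem \ref{thm:main}, it has no strong solution. This proves (iii). \qed

\section{Uniqueness}\label{sec:uniqueness}

It remains to prove Theorem \ref{thm:small}(iii). We compare two solutions through the $L^2$ distance of their potentials. The point is that the growth rate of this distance involves only the quantity controlled in \eqref{eq:D2A}, and requires no ellipticity.

\begin{lemma}\label{lem:stability}
Let $f$ and $g$ be smooth solutions with the same mass. Put $\bar f=\frac12(f+g)$ and $u=a[f]-a[g]$. If $\norm{\nabla^2A[\bar f(t)]}_{L^\infty}$ is locally bounded for $t>0$, then for almost every $t$,
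\[
\frac{\rm d}{{\rm d}t}\norm u_{L^2}^2\lesssim\norm{\nabla^2A[\bar f]}_{L^\infty}\norm u_{L^2}^2 .
\]
\end{lemma}

\begin{proof}
Write $h=f-g=-\Delta u$, $A=A[\bar f]$, $a=a[\bar f]$ and $S=A[h]$. The function $h$ is bounded, with mean zero and finite first moment, so $u\in H^2$. On the Fourier side, $\hat S=|\xi|^{-2}(\xi\otimes\xi)\hat u$. Hence $S\in H^2$ and
\[
\norm S_{L^2}=\norm u_{L^2},\qquad \operatorname{tr}S=u,\qquad\nabla\cdot S=\nabla u,\qquad\Delta S=\nabla^2u .
\]
Moreover, the tensors $\partial_kS_{ij}$ and $\partial_kA_{ij}$ are fully symmetric. We sum over repeated indices.

Subtracting the two equations gives
\[
\partial_th=\partial_i\partial_j\big(A_{ij}h+S_{ij}\bar f\big)-2\nabla\cdot\big(h\nabla a+\bar f\nabla u\big).
\]
Since $h=-\Delta u$ and $\bar f=-\Delta a$,
\[
h\nabla a+\bar f\nabla u=-\nabla\cdot\Theta,\qquad \Theta=\nabla a\otimes\nabla u+\nabla u\otimes\nabla a-(\nabla a\cdot\nabla u)\Id .
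\]
Thus $\partial_th=\partial_i\partial_jH_{ij}$ with $H=Ah+S\bar f+2\Theta$, and $H$ is bounded in $L^2$ locally in time. It follows that $u$ is locally Lipschitz in time with values in $L^2$, and
\[
\frac12\frac{\rm d}{{\rm d}t}\norm u_{L^2}^2=-\int H:S=\int\Delta u\;A:S-\int\bar f|S|^2-4\int S\nabla a\cdot\nabla u+2\int u\,\nabla a\cdot\nabla u .
\]

Write $X\equiv Y$ if $|X-Y|\lesssim\norm{\nabla^2A}_{L^\infty}\norm u_{L^2}^2$. Note that $\bar f=-\Delta\operatorname{tr}A$ is controlled by $\nabla^2A$. The second term above is non-positive. For the last two terms,
\[
\int u\,\nabla a\cdot\nabla u=\frac12\int\bar fu^2\equiv0,\qquad \int S\nabla a\cdot\nabla u=-\int u\,\nabla a\cdot\nabla u-\int u\,S:\nabla^2a\equiv0 .
\]
For the first term,
\[
\int\Delta u\;A:S\equiv\int u\,A:\nabla^2u+2\int u\,\partial_kA_{ij}\,\partial_kS_{ij}\equiv-\int A\nabla u\cdot\nabla u+2\int u\,\partial_kA_{ij}\,\partial_kS_{ij}.
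\]
The first integral on the right has the good sign. In the second, we integrate by parts twice, use $\partial_ku=\partial_lS_{kl}$, and then use the symmetries:
\[
\int u\,\partial_kA_{ij}\,\partial_kS_{ij}\equiv-\int\partial_kA_{ij}\,\partial_lS_{kl}\,S_{ij}\equiv\int\partial_kA_{ij}\,S_{kl}\,\partial_iS_{jl}=\frac12\int\partial_kA_{ij}\,\partial_i\big(S_{kl}S_{jl}\big)\equiv0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}(iii)]
Let $f$ and $g$ be smooth solutions with datum $\mu$, both obeying \eqref{eq:small}. By \eqref{eq:D2A} and Lemma \ref{lem:stability},
\[
\frac{\rm d}{{\rm d}t}\norm u_{L^2}^2\le\frac{C\eps_0|\log\eps_0|}t\norm u_{L^2}^2\le\frac1{6t}\norm u_{L^2}^2,
\]
provided $\eps_0$ was fixed small enough at the outset. On the other hand, conservation of mass and \eqref{eq:trace} with $\varphi=e^{-i\xi\cdot v}$ give $|\hat f(s,\xi)-\hat g(s,\xi)|\le C_\mu\min\{1,s^{2/3}|\xi|^2\}$. Hence
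\[
\norm{u(s)}_{L^2}^2\le C_\mu\int\min\big\{|\xi|^{-4},s^{4/3}\big\}\dd\xi\le C_\mu s^{1/3}.
\]
Therefore $\norm{u(t)}_{L^2}^2\le C_\mu(t/s)^{1/6}s^{1/3}$ for all $0<s<t\le T$. Letting $s\to0$ gives $u(t)=0$, so $f=g$.
\end{proof}

\end{document}
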